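\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CP}{\mathcal P}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[Homoclinic orbits in generic convex billiards]{On the generic
existence of homoclinic orbits in convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37C83, 37C29, 37J46}
\keywords{Convex billiards, homoclinic orbits, generic dynamics, Morse theory}

\begin{abstract}
We prove that in a $C^\infty$-generic strictly convex body of any
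dimension every hyperbolic periodic billiard orbit has a transverse
homoclinic orbit. Consequently, the convex billiards with a horseshoe
form a $C^\infty$-open and dense set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that for a $C^\infty$-generic smooth strictly convex body in
$\R^{n+1}$, $n\geq 1$, every hyperbolic periodic orbit of the billiard map
has a transverse homoclinic orbit. There is no restriction on the
dimension, or on the period or Morse index of the orbit.

The expectation that hyperbolic periodic orbits of a typical conservative
system have homoclinic orbits goes back to Poincar\'e. For symplectic
diffeomorphisms it holds in the $C^1$-topology, by the work of Takens and
Xia, \cite{Ta,Xi}. In the $C^\infty$-topology it holds for area-preserving
maps of surfaces; see \cite{Pi,Ol,LCS}. The proofs of the latter results
use the fact that invariant manifolds are curves which locally separate
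the phase space.

Billiards add a further difficulty: only the table may be perturbed, and
such a perturbation is never local in the phase space. For planar convex
tables the conjecture was proved by Xia and Zhang, \cite{XZ}, again by
methods of surface topology; see also \cite{Ch,Do} for earlier results.

Much less is known when $n\geq2$. Homoclinic orbits have been studied for
perturbations of ellipsoids, where the unperturbed table already has
them, \cite{DFR,BDR}. The work of Clarke and Turaev on Arnold diffusion in
billiards, \cite{CT}, takes a transverse homoclinic geodesic on the
boundary as a hypothesis. The result closest to ours is due to Bessa, Del
Magno, Lopes Dias, Gaiv\~ao and Torres, \cite{BDLGT}, who proved that tables
with a horseshoe are $C^2$-open and dense. Their proof relies on a version
of Franks' lemma, a tool specific to the $C^2$-topology, and it does not
produce a homoclinic orbit to a prescribed periodic orbit. To our
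knowledge, for $n\geq 2$ both the conjecture and the $C^\infty$-density of
horseshoes have been open. We settle these questions in Theorem
\ref{thm:generic} and Corollary \ref{cor:horseshoe}.

Our starting point is the argument of \c{C}ineli, Ginzburg and G\"urel in
\cite{CGG}, which builds on \cite{GG}. There, the iterates of a hyperbolic
orbit are separated from the rest of the Floer complex by an energy gap,
uniformly in the iteration and under small perturbations. They therefore
create bars of definite length, and this lower bound is played against an
upper bound, the spectral norm. The remaining case in \cite{CGG} is handled
by a monotone perturbation, through the strong closing lemma of \cite{CS}.

We combine these two ideas in one argument. Let $x$ be a hyperbolic orbit,
and inflate the table everywhere except at the vertices of $x$. If this
never creates a homoclinic orbit, then the lengths of all other long
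periodic orbits grow arbitrarily fast, while those of the iterates of $x$
stay fixed. As a result, the homology class of a high iterate of $x$
persists in a window of lengths of any prescribed size. The upper bound now
comes from the size of the table: adding one reflection to a closed polygon
changes its length by a bounded amount. Hence the class must also be seen
among polygons with one vertex more or one vertex fewer, where there is no
orbit to carry it.

\begin{Remark}
Several other ingredients have precedents. Extracting compactness from a
monotone parameter is Struwe's trick, \cite{Str}. Bernard used it to find
homoclinic orbits for a dense set of energies, \cite{Be}, and a related idea
underlies Irie's closing lemma, \cite{Ir}. Contreras and Mazzucchelli,
\cite{CM}, create a homoclinic orbit to a minimal closed geodesic by
enlarging the metric away from it. The generating function we use is the
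one of Bialy and Mironov, \cite{BM,Bi}. Morse theory on cyclic configuration
spaces is due to Farber and Tabachnikov, \cite{FT}, and Lemma
\ref{lem:collision} is a variant of their treatment of collisions.
\end{Remark}

\section{Preliminaries and notation}
\label{sec:prelim}

This section fixes conventions and collects some elementary facts about
billiards. All functions are $C^\infty$, and homology is taken with
coefficients in $\Z/2$.

A \emph{table} is a convex body $\Omega\subset\R^{n+1}$ whose boundary is
smooth and has positive definite second fundamental form. We identify a
table with its support function $h\in C^\infty(S^n)$. Functions on $S^n$ are
always extended to $\R^{n+1}$ to be positively homogeneous of degree one;
then $h$ is subadditive. The boundary point with outer unit normal $\nu$ is
$\nabla h(\nu)$, and the second fundamental form at this point is the
inverse of
\[
  R(\nu)=D^2h(\nu)|_{\nu^\perp}=\Hess_{S^n}h(\nu)+h(\nu)I .
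\]
The space $\CB$ of tables is the open subset of $C^\infty(S^n)$ given by the
condition $R>0$. In particular, it is a second countable Baire space.

We record a reflection by its incoming and outgoing unit directions. The
phase space is thus $\CP=\{(u,u')\in S^n\times S^n\mid u\neq u'\}$ for every
table. The billiard map is a symplectic diffeomorphism
$\beta_h\colon\CP\to\CP$, for a suitable symplectic form, and it depends
smoothly on $h$. An orbit is a sequence $(u_j)_{j\in\Z}$ with
$\beta_h(u_{j-1},u_j)=(u_j,u_{j+1})$. Its \emph{weights}, \emph{normals} and
\emph{vertices} are
\[
  w_j=|u_j-u_{j+1}|,\qquad \nu_j=(u_j-u_{j+1})/w_j,\qquad
  y_j=\nabla h(\nu_j).
\]
We have $y_j-y_{j-1}=t_ju_j$, where $t_j>0$ is the length of the chord, and
$\langle\nu_j,u_j\rangle=-\langle\nu_j,u_{j+1}\rangle=w_j/2$. The
\emph{reverse} of $x=(u_j)$ is the orbit $\bar x=(-u_{-j})$. Every periodic
orbit has minimal period at least two.

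There is $\kappa>0$, uniform over compact families of tables, such that
along every orbit
\begin{equation}
\label{eq:est}
  \kappa w_j\leq t_j,\,t_{j+1}\leq w_j/\kappa
  \qquad\text{and}\qquad |w_{j+1}-w_j|\leq w_j^2/\kappa .
\end{equation}
The first estimate follows by comparing $\Omega$ with an inner and an outer
ball tangent at $y_j$. For the second, take a defining function of $\Omega$
with unit gradient along $\partial\Omega$, and let $f$ be its restriction to
the chord from $y_j$ to $y_{j+1}$, of length $t$. The trapezoid rule gives
$0=\int_0^tf'=t(w_{j+1}-w_j)/4+O(t^3)$.

For $N\geq2$ and $u\in(S^n)^N$, with indices taken modulo $N$, set
\[
  L(u)=\sum_{j=1}^N h(u_j-u_{j+1}),\qquad
  G_N=\{u\mid u_j\neq u_{j+1}\text{ for all }j\in\Z/N\}.
\]
The function $L$ is continuous, and it is smooth on $G_N$. A point of $G_N$
is critical if and only if $y_j-y_{j-1}$ is parallel to $u_j$ for all $j$.
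Since $\langle\nu_j,u_j\rangle>0>\langle\nu_{j-1},u_j\rangle$, strict
convexity forces $y_j-y_{j-1}$ to be a positive multiple of $u_j$. Hence the
critical points are exactly the $N$-periodic orbits. The critical value is
$\sum\langle y_j-y_{j-1},u_j\rangle=\sum t_j$, the length. The advantage of
this variational principle is that $L$ is linear, and so monotone, in $h$.

Along any orbit, the same sum taken over $j\in\Z$ has a formal Hessian $A$.
This is a symmetric three-term difference operator on sequences
$\xi_j\in T_{u_j}S^n$. Its off-diagonal blocks are invertible, because the
kernel $\R\nu_j$ of $D^2h(u_j-u_{j+1})$ is transverse to $T_{u_j}S^n$ and to
$T_{u_{j+1}}S^n$. The solutions of $A\xi=0$, called \emph{Jacobi fields}, are
the orbits of $D\beta_h$. In particular, all iterates of a hyperbolic
periodic orbit are non-degenerate critical points. We will also use the
following fact:
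\begin{equation}
\label{eq:jacobi}
  \text{\emph{if $\xi$ is a Jacobi field and $\xi_i-\xi_{i+1}\in\R\nu_i$ for
  $i=j-1,j$, then $\xi=0$.}}
\end{equation}
Indeed, the vertices $y_{j-1}$ and $y_j$ then do not move to first order,
so $\xi_j=0$. Hence $\xi_{j+1}\in\R\nu_j\cap T_{u_{j+1}}S^n=0$.

Let $x$ be a hyperbolic periodic orbit. A \emph{homoclinic orbit} of $x$ is
an orbit in $W^u(x)\cap W^s(x)$ other than $x$. By a \emph{cycle} of $x$ we
mean either a homoclinic orbit or, when $\bar x\neq x$, a pair of orbits, one
in $W^u(x)\cap W^s(\bar x)$ and one in $W^u(\bar x)\cap W^s(x)$. If the
intersections along a cycle are transverse, then $x$ has a transverse
homoclinic orbit, by the inclination lemma. A transverse homoclinic orbit
persists under $C^1$-small perturbations of the map, and it gives rise to a
horseshoe. See \cite[Ch.\ 6]{KH} for these facts.

\section{Main results}
\label{sec:results}

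The heart of the paper is the following connecting theorem. It says that a
cycle appears in every family of tables obtained by pushing the boundary
outward away from the vertices of the orbit.

\begin{Theorem}
\label{thm:connect}
Let $x$ be a hyperbolic periodic orbit of a table $h$, and let $X\subset S^n$
be its set of normals. Assume that
\begin{equation}
\label{eq:star}
  \text{$x$ and $\bar x$ are the only orbits all of whose normals lie in $X$.}
\end{equation}
Let $F\geq0$ be a function on $S^n$ which vanishes exactly on $X$ and has zero
$2$-jet there. Let $\delta>0$ be such that $h_s=h+sF$ is a table for all
$s\in[0,\delta]$. Then $x$ has a cycle in the table $h_s$ for some
$s\in[0,\delta]$.
\end{Theorem}

One can take, for instance, $F(\nu)=\prod_{\nu'\in X}|\nu-\nu'|^4$. Note that
$x$ is an orbit of every $h_s$, with the same vertices and the same
linearization, and that \eqref{eq:star} holds for every $h_s$. Condition
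\eqref{eq:star} is generic, as we recall in Section \ref{sec:pf-generic}.
Hyperbolic orbits are easy to come by.

\begin{Example}
\label{ex:diameter}
Assume that the width $b(\nu)=h(\nu)+h(-\nu)$ has a non-degenerate maximum at
$\nu$. This can be achieved by subtracting from $h$ a small multiple of an
even function $\geq 0$ with non-degenerate zeros at a pair of antipodal
maximum points of $b$. Then $u_j=(-1)^j\nu$ is a $2$-periodic orbit, and it is
hyperbolic. Indeed, setting $R_j=R((-1)^j\nu)$ and
$\zeta_j=\xi_j-\xi_{j+1}$, we obtain from Taylor's formula
\[
  \langle A\xi,\xi\rangle
  =\sum_j\Big(\tfrac12\langle R_j\zeta_j,\zeta_j\rangle-b(\nu)|\xi_j|^2\Big)
  \leq\sum_j\big\langle\big(R(\nu)+R(-\nu)-b(\nu)I\big)\xi_j,\xi_j\big\rangle .
\]
The operator on the right is $\Hess b(\nu)$, which is negative definite. The
same inequality holds, with sums over one period, for complex sequences
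with $\xi_{j+2}=\lambda\xi_j$ and $|\lambda|=1$. So no non-zero sequence of this
form is a Jacobi field, and there are no multipliers on the unit circle.
\end{Example}

From Theorem \ref{thm:connect} we deduce our main result.

\begin{Theorem}
\label{thm:generic}
For every $n\geq1$ there is a $C^\infty$-residual set of tables in $\R^{n+1}$
for which every hyperbolic periodic orbit has a transverse homoclinic
orbit.
\end{Theorem}

For $n=1$ this gives a new proof of the theorem of Xia and Zhang. The next
statement strengthens the main result of \cite{BDLGT} from $C^2$-density to
$C^\infty$-density.

\begin{Corollary}
\label{cor:horseshoe}
For every $n\geq1$, the tables in $\R^{n+1}$ whose billiard map has a
transverse homoclinic orbit form a $C^2$-open and $C^\infty$-dense set. Each
such billiard has a horseshoe. Hence it has positive topological entropy,
and its number of periodic orbits grows exponentially.
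\end{Corollary}

\begin{proof}
On compact subsets of $\CP$, the map $\beta_h$ depends continuously in the
$C^1$-topology on $h$ in the $C^2$-topology. This gives openness. By Example
\ref{ex:diameter}, the open set of tables with a hyperbolic periodic orbit is
$C^\infty$-dense. Its intersection with the residual set of Theorem
\ref{thm:generic} is therefore $C^\infty$-dense too.
\end{proof}

\section{Proofs and further remarks}
\label{sec:proofs}

We prove Theorem \ref{thm:connect} in Section \ref{sec:pf-connect} and
Theorem \ref{thm:generic} in Section \ref{sec:pf-generic}.

\subsection{Proof of Theorem \ref{thm:connect}}
\label{sec:pf-connect}

Throughout this subsection we assume, arguing by contradiction, that $x$ has
no cycle in $h_s$ for any $s\in[0,\delta]$. After a translation, $h>0$. Let
$m\geq2$ be the minimal period of $x$, and let $\ell$ be its length. The
function $L$ of the table $h_s$ is
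\[
  L_s=L_0+s\Phi,\qquad\text{where}\quad
  \Phi(u)=\sum_jF(u_j-u_{j+1})=\sum_j w_jF(\nu_j)\geq0 .
\]
By \eqref{eq:star}, a critical point of $L_s$ on $G_N$ has $\Phi=0$ only if it
is an iterate of $x$ or $\bar x$, up to a cyclic shift. We call such critical
points \emph{stationary}. They exist only when $m$ divides $N$.

Our first lemma says that all other long orbits move fast. It is the only
step which uses the absence of cycles.

\begin{Lemma}
\label{lem:speed}
For every $C>0$ there is $\Lambda$ with the following property. For any $N$
and any $s\in[0,\delta]$, every non-stationary critical point $u$ of $L_s$ on
$G_N$ with $L_s(u)\geq\Lambda$ satisfies $\Phi(u)>C$.
\end{Lemma}

\begin{proof}
Suppose not. Then there are non-stationary critical points $u^i\in G_{N_i}$
of $L_{s_i}$ with $\Phi(u^i)\leq C$ and with lengths tending to infinity. We
may assume that $s_i\to s$. Note that $N_i\to\infty$ and that, by
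\eqref{eq:est}, the sum of the weights of $u^i$ over its $N_i$ reflections
tends to infinity.

\emph{Step 1: the weights are bounded away from zero.} Call a string of
consecutive reflections a \emph{block} if its weights add up to a number in
$[1/4,1/2]$. We claim that there are $\bar w\in(0,1/4]$ and $c>0$, independent
of the parameter in $[0,\delta]$, such that every block with all
$w_j\leq\bar w$ satisfies $\sum w_jF(\nu_j)\geq c$.

Let $e$ be the first direction in the block. All its directions are within
$1/2$ of $e$, so $\langle u_j,e\rangle\geq1/2$. By \eqref{eq:est}, the numbers
$z_j=\langle y_j,e\rangle$ satisfy $z_{j+1}-z_j\geq\kappa w_j/2$. Hence the
reflections with $z_j$ in a given interval of length $2\rho$ have total weight
at most $4\rho/\kappa+\bar w$. Choose $\rho$ and $\bar w$ so small that
$m(4\rho/\kappa+\bar w)\leq1/8$. Then the reflections at distance more than
$\rho$ from all vertices of $x$ have total weight at least $1/8$. At these
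reflections $F(\nu_j)$ is bounded from below by a positive constant. This
proves the claim.

Fix an integer $q$ with $qc>C$, and set $w_*=\bar we^{-q/(2\kappa)}$. Suppose
that some weight of $u^i$, say $w_0$, is less than $w_*$. By \eqref{eq:est},
\[
  w_J\leq w_0\prod_{0\leq j<J}(1+w_j/\kappa)\leq\bar w
  \qquad\text{as long as}\quad \sum_{0\leq j<J}w_j\leq q/2 .
\]
So, starting from $j=0$, we can form $q$ consecutive blocks with all weights
at most $\bar w$. For large $i$ they fit within $N_i$ reflections, and hence
$\Phi(u^i)\geq qc>C$. This is impossible. Thus all weights of $u^i$ are at
least $w_*$ when $i$ is large.

\emph{Step 2: the limit contains a cycle.} By Step 1, the orbits $u^i$ lie in
a fixed compact subset of $\CP$. Passing to a subsequence, we may assume that
they converge in the Hausdorff metric to a compact $\beta_{h_s}$-invariant set
$\Xi$. Since $N_i\to\infty$, every orbit in $\Xi$ satisfies
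$\sum_{j\in\Z}F(\nu_j)\leq C/w_*$. Its normals therefore approach $X$ as
$j\to\pm\infty$. By \eqref{eq:star}, its $\alpha$- and $\omega$-limit sets lie
in $x\cup\bar x$. A compact limit set cannot be the disjoint union of two
non-empty closed invariant sets, so each of these limit sets is either $x$ or
$\bar x$. In particular, $\Xi$ contains at least one of $x$ and $\bar x$.

Let $O\in\{x,\bar x\}$ be contained in $\Xi$. By hyperbolicity, $O$ has a
compact neighborhood $U$ with two properties. First, for large $i$, the orbit
$O$ is the only orbit of $\beta_{h_{s_i}}$ contained in $U$. Second, every
forward orbit of $\beta_{h_s}$ contained in $U$ converges to $O$. The orbits
$u^i$ thus leave $U$, and they also have points converging to $O$. Going
backward from such a point, let $p_i$ be the first point outside $U$ that we
meet. The number of steps taken tends to infinity, because $O$ is invariant
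and lies in the interior of $U$. A limit point $p\in\Xi$ of the $p_i$ is not in
the interior of $U$, while all its forward images lie in $U$. Hence
$p\in W^s(O)\setminus O$, and the $\alpha$-limit set of $p$ is one of the
orbits $x,\bar x$ contained in $\Xi$.

If for some $O$ this $\alpha$-limit set is $O$ itself, we have a homoclinic
orbit of $x$ or of $\bar x$. Reversing it in the second case, we get a
homoclinic orbit of $x$. Otherwise $x\neq\bar x$, both orbits lie in $\Xi$, and
there are connecting orbits in both directions. In either case $x$ has a cycle
in $h_s$, contrary to our assumption.
\end{proof}

The manifold $G_N$ is not compact. The next lemma shows that this does not
affect the Morse theory of superlevel sets. Set
\[
  Z=\{u\in(S^n)^N\mid L_\delta(u)\geq1\}
  \qquad\text{and}\qquad \Theta=\sum_j\log w_j\colon G_N\to\R .
\]

\begin{Lemma}
\label{lem:collision}
For every $N$ there are a constant $r_0$ and a smooth family of vector fields
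$Y_s$, $s\in[0,\delta]$, on $G_N$ such that
\begin{itemize}
\item[(i)] on $Z\cap G_N$ we have $dL_s(Y_s)\geq0$, with equality only at
  critical points of $L_s$;
\item[(ii)] on $Z\cap\{\Theta\leq-r_0\}$ we have $d\Theta(Y_s)>0$ and
  $dL_s(Y_s)>0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $u^0\in Z\setminus G_N$. Since $L_\delta(u^0)>0$, the entries of $u^0$ are
not all equal. So $u^0_{j-1}=u^0_j\neq u^0_{j+1}$ for some $j$. Near $u^0$,
consider the vector field $V$ which moves only $u_j$, with velocity
\[
  \langle u_j,u_{j-1}\rangle u_j-u_{j-1}=-v+O(|v|^2),
  \qquad\text{where}\quad v=u_{j-1}-u_j .
\]
At points of $G_N$ near $u^0$ we have $d\Theta(V)=1+O(|v|)$. Moreover, with
$y_j=\nabla h_s(u_j-u_{j+1})$,
\[
  dL_s(V)=\big\langle y_j-\nabla h_s(v),-v\big\rangle+O(|v|^2)
  =h_s(v)-\langle y_j,v\rangle+O(|v|^2).
\]
The unit vector $v/|v|$ is almost orthogonal to $u_j$, whereas
$\langle\nu_j,u_j\rangle=w_j/2$ is bounded away from zero. Thus $v/|v|$ stays
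away from $\nu_j$. By strict convexity,
$h_s(v)-\langle y_j,v\rangle\geq\mathrm{const}\cdot|v|$ with a positive
constant, uniformly in $s$. Hence $d\Theta(V)>0$ and $dL_s(V)>0$ on $G_N$ near
$u^0$.

A partition of unity now gives one vector field $V$ for which both
inequalities hold at all points of $G_N$ in a neighborhood of the compact set
$Z\setminus G_N$. This neighborhood contains $Z\cap\{\Theta\leq-r_0+1\}$ when
$r_0$ is large. Set $Y_s=\chi V+(1-\chi)\nabla L_s$, where $\chi$ is a cut-off
function equal to $1$ for $\Theta\leq-r_0$ and to $0$ for
$\Theta\geq-r_0+1/2$.
\end{proof}

Thus, in the region $L_s>1$, the flow of $Y_s$ is a gradient-like flow for
$L_s$, and it preserves the sets $\{\Theta\geq-r\}$, $r\geq r_0$, in forward
time. The intersections of these sets with $Z$ are compact and exhaust
$Z\cap G_N$. So the usual results of Morse theory apply to the superlevel
sets of $L_s$ on $G_N$ at levels greater than $1$.

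We now fix the constants. Set
\[
  B=4\max_{S^n}h_\delta,\qquad \sigma=\delta/8,\qquad C=5B/\sigma,
\]
and let $\Lambda$ be given by Lemma \ref{lem:speed} for this $C$. Choose
$k\geq2$ such that $T:=k\ell$ satisfies $T-3B>\max\{\Lambda,1\}$, and put
$N=km$. Since $m\geq2$, there are no stationary points in $G_{N-1}$ or in
$G_{N+1}$. The stationary points in $G_N$ are non-degenerate and have critical
value $T$, and their Hessians do not depend on $s$. They are permuted
transitively by the cyclic shifts and the reversal, which preserve $L_s$. So
their Hessians all have the same number $d$ of positive eigenvalues.

For a subset $E$ of a product of spheres and for $a<b$, write
\[
  H_*^s(E;a,b)=H_*\big(E\cap\{L_s>a\},\,E\cap\{L_s>b\}\big).
\]
Inclusions induce maps $H^s_*(E;a,b)\to H^{s'}_*(E;a',b')$ whenever $s\leq s'$,
$a\geq a'$ and $b\geq b'$. Unlabeled arrows below are maps of this kind. We say
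that a class in $H_*^s(E;a,b)$ \emph{dies at} $s'$ if its image in
$H_*^{s'}(E;a,b)$ is zero. For $a<b<c$, the exact sequence of the triple
\begin{equation}
\label{eq:triple}
  H_i^s(E;b,c)\to H_i^s(E;a,c)\to H_i^s(E;a,b)
  \xrightarrow{\ \partial\ }H_{i-1}^s(E;b,c)\to H_{i-1}^s(E;a,c)
\end{equation}
is natural with respect to these maps.

\begin{Lemma}
\label{lem:vanish}
Let $N'\in\{N-1,N,N+1\}$ and $T-3B\leq a<b\leq T+2B$. If $N'=N$, assume also
that $T\notin[a,b]$. Then every class in $H_*^s(G_{N'};a,b)$ dies at $s'$,
provided that $0\leq s$ and $s+\sigma\leq s'\leq\delta$.
\end{Lemma}

\begin{proof}
No stationary point of $G_{N'}$ has its value in $[a,b]$. So, by Lemma
\ref{lem:speed}, we have $\Phi>C$ at every critical point of $L_\tau$,
$\tau\in[0,\delta]$, with value in $[a,b]$.

Represent the class by a relative cycle. Its support is a compact subset of
$\{L_s>a\}\cap\{\Theta\geq-r\}$ for some $r\geq r_0$, where $r_0$ and $Y_\tau$ are
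given by Lemma \ref{lem:collision} for $G_{N'}$. Let $g\colon[s,s']\to[a,b]$ be
the affine function with $g(s)=a$ and $g(s')=b$. Then $g'\leq5B/\sigma=C$. The set
\[
  \big\{(\tau,u)\mid \Theta(u)\geq-r,\ L_\tau(u)=g(\tau),\ \Phi(u)\leq C\big\}
\]
is compact, and $dL_\tau(Y_\tau)>0$ on it. Choose $\lambda>0$ so that
$\lambda\,dL_\tau(Y_\tau)>C$ on this set.

Move the cycle by the equation $\dot u=\lambda Y_\tau(u)$, $\tau\in[s,s']$. Along a
solution,
\[
  \frac{d}{d\tau}L_\tau\big(u(\tau)\big)=\lambda\,dL_\tau(Y_\tau)+\Phi\geq0 .
\]
By Lemma \ref{lem:collision}, the solution stays in $Z\cap\{\Theta\geq-r\}$, and so
it exists on all of $[s,s']$. Whenever $L_\tau(u(\tau))=g(\tau)$, the derivative
above is greater than $C\geq g'$. Hence the inequality $L_\tau(u(\tau))>g(\tau)$,
which holds at $\tau=s$, holds for all $\tau$. In particular, the cycle ends up in
$\{L_{s'}>b\}$. Finally,
$L_{s'}(u(\tau))\geq L_\tau(u(\tau))\geq L_s(u(s))$, so the whole deformation takes
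place in the pair $(\{L_{s'}>a\},\{L_{s'}>b\})$.
\end{proof}

The next lemma says that in wide windows, and over a long enough interval of
parameters, only the stationary points are visible, and that they really are
visible.

\begin{Lemma}
\label{lem:persist}
\leavevmode
\begin{itemize}
\item[(i)] For $i\neq d$, every class in $H_i^\sigma(G_N;T-2B,T+2B)$ dies at
  $4\sigma$.
\item[(ii)] The map
  $H_d^\sigma(G_N;T-2B,T+2B)\to H_d^{6\sigma}(G_N;T-3B,T+B)$ is non-zero.
\end{itemize}
\end{Lemma}

\begin{proof}
We omit $G_N$ from the notation. Call $s$ \emph{regular} if all critical points
of $L_s$ on the level $T$ are stationary. A parameter which is not regular is a
critical value of the smooth function $(T-L_0)/\Phi$ on $G_N\cap\{\Phi>0\}$. By
Sard's theorem, regular parameters are dense. Fix regular parameters
$s_1\in(2\sigma,3\sigma)$ and $s_2\in(7\sigma,8\sigma)$.

For small $\epsilon\in(0,B)$, the stationary points are the only critical points
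of $L_{s_1}$ and of $L_{s_2}$ with values in $[T-\epsilon,T+\epsilon]$. Hence, for
$s=s_1,s_2$, the group $H^s_*(T-\epsilon,T+\epsilon)$ is concentrated in degree $d$,
and it has a basis formed by the ascending discs of the stationary points.

(i) Let $\alpha\in H_i^\sigma(T-2B,T+2B)$. By Lemma \ref{lem:vanish}, its image in
$H_i^\sigma(T-2B,T-\epsilon)$ dies at $s_1$. By \eqref{eq:triple}, the image of
$\alpha$ at $s_1$ thus comes from $H_i^{s_1}(T-\epsilon,T+2B)$. Since
$H_i^{s_1}(T-\epsilon,T+\epsilon)=0$, it even comes from
$H_i^{s_1}(T+\epsilon,T+2B)$. All classes in the last group die at $4\sigma$, by
Lemma \ref{lem:vanish}.

(ii) Let $D$ be a small closed $d$-disc centered at a stationary point and
tangent to the positive eigenspace of the Hessian. Then $L_{s_2}\geq L_0>T$ on $D$
away from the center. Decreasing $\epsilon$, we may assume that $L_0>T+\epsilon$ on
$\partial D$. The disc defines a class $\alpha_0\in H_d^0(T-\epsilon,T+\epsilon)$
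whose image in $H_d^{s_2}(T-\epsilon,T+\epsilon)$ is non-zero.

The class $\partial\alpha_0\in H_{d-1}^0(T+\epsilon,T+2B)$ dies at $\sigma$. So the
image of $\alpha_0$ at $\sigma$ lifts to a class
$\alpha\in H_d^\sigma(T-\epsilon,T+2B)$.

Suppose that the map in (ii) is zero. Then $\alpha$ goes to zero in
$H_d^{6\sigma}(T-3B,T+B)$. By \eqref{eq:triple}, its image in
$H_d^{6\sigma}(T-\epsilon,T+B)$ is the boundary of a class in
$H_{d+1}^{6\sigma}(T-3B,T-\epsilon)$, and this class dies at $s_2$. Hence $\alpha$
goes to zero in $H_d^{s_2}(T-\epsilon,T+B)$, and so in
$H_d^{s_2}(T-\epsilon,T+\epsilon)$. But there its image is the image of $\alpha_0$,
which is non-zero.
\end{proof}

To finish the proof, we show that the map in Lemma \ref{lem:persist}(ii) is zero
after all. For $N'=N,N+1$, consider the space of open strings
\[
  O_{N'}=\{u\in(S^n)^{N'}\mid u_j\neq u_{j+1}\text{ for }1\leq j<N'\}.
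\]
We use on it the same cyclic sum $L_s$, including the term $h_s(u_{N'}-u_1)$. The
set $\{u_{N'}=u_1\}$ is a closed submanifold of $O_{N'}$ of codimension $n$, and its
complement is $G_{N'}$. Forgetting $u_{N'}$ identifies this submanifold with
$G_{N'-1}$ and preserves $L_s$, because $h_s(0)=0$. Superlevel sets are open.
Therefore the Thom isomorphism gives an exact sequence
\begin{multline}
\label{eq:gysin}
  H^s_{i+1-n}(G_{N'-1};a,b)\to H^s_i(G_{N'};a,b)\\
  \to H^s_i(O_{N'};a,b)\to H^s_{i-n}(G_{N'-1};a,b),
\end{multline}
natural in $s$, $a$ and $b$.

First take $N'=N+1$, and let $\alpha\in H_d^\sigma(O_{N+1};T-2B,T+2B)$. Its image
under the last arrow of \eqref{eq:gysin} lies in $H^\sigma_{d-n}(G_N;T-2B,T+2B)$.
Since $d-n\neq d$, this image dies at $4\sigma$ by Lemma \ref{lem:persist}(i). So
the image of $\alpha$ at $4\sigma$ comes from $H_d^{4\sigma}(G_{N+1};T-2B,T+2B)$. By
Lemma \ref{lem:vanish}, we conclude that
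\begin{equation}
\label{eq:N+1}
  \text{every class in $H_d^\sigma(O_{N+1};T-2B,T+2B)$ dies at $5\sigma$.}
\end{equation}

Next, define $\iota\colon O_N\to O_{N+1}$ by $\iota(u)=(u_1,\dots,u_N,-u_N)$, and let
$\pi\colon O_{N+1}\to O_N$ forget the last entry. Then $\pi\iota=\mathrm{id}$. Since
$h_s$ is subadditive and $0\leq h_s(u-u')\leq B/2$ for unit vectors $u$ and $u'$, we
have
\[
  L_s\circ\iota\geq L_s\qquad\text{and}\qquad L_s\circ\pi\geq L_s-B .
\]
Hence the map
\begin{equation}
\label{eq:ON}
  H_d^\sigma(O_N;T-2B,T+2B)\to H_d^{5\sigma}(O_N;T-3B,T+B)
\end{equation}
factors as $\iota_*$, followed by the map in \eqref{eq:N+1}, followed by $\pi_*$. So
it is zero.

Finally, take $N'=N$, and let $\alpha\in H_d^\sigma(G_N;T-2B,T+2B)$. Since
\eqref{eq:ON} is zero, the image of $\alpha$ in $H_d^{5\sigma}(G_N;T-3B,T+B)$ vanishes
in the homology of $O_N$. By \eqref{eq:gysin}, this image comes from
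$H_{d+1-n}^{5\sigma}(G_{N-1};T-3B,T+B)$. By Lemma \ref{lem:vanish}, it dies at
$6\sigma$. This contradicts Lemma \ref{lem:persist}(ii), and Theorem
\ref{thm:connect} is proved. \qed

\subsection{Proof of Theorem \ref{thm:generic}}
\label{sec:pf-generic}

A hyperbolic periodic orbit has a unique continuation to nearby tables. By second
countability, there are countably many open sets $\mathcal U_i\subset\CB$ and
continuous families $x_i(h)$, $h\in\mathcal U_i$, of hyperbolic periodic orbits such
that every hyperbolic periodic orbit of every table occurs in one of these families.
The set of $h\in\mathcal U_i$ for which $x_i(h)$ has a transverse homoclinic orbit is
open. It suffices to show that this set is dense in $\mathcal U_i$. Indeed, its
complement in $\mathcal U_i$ is then nowhere dense in $\CB$, and the union of these
complements is meager.

So let $x$ be a hyperbolic periodic orbit of $h$. We make four successive
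perturbations, each arbitrarily small in the $C^\infty$-topology, and we keep the
notation $h$ and $x$. The vertices of $x$ are denoted by $x_j$, and its set of normals
by $X$.

\emph{Step 1.} By a theorem of Stojanov, \cite{Sto}, for a $C^\infty$-generic domain
in $\R^{n+1}$ any two periodic billiard trajectories with a common reflection point
coincide as closed polygons, up to orientation. Perturb $h$ so that this holds. An
orbit whose normals all lie in $X$ takes finitely many values in $\CP$, and so it is
periodic. Hence \eqref{eq:star} holds.

\emph{Step 2.} We arrange that for every $j$
\begin{equation}
\label{eq:nonconj}
  \text{$x_j$ is a non-degenerate critical point of
  $y\mapsto|y-x_{j-1}|+|y-x_{j+1}|$ on $\partial\Omega$.}
\end{equation}
Replace $h$ by $h+\eta G_0$, where $G_0$ has zero $1$-jet and Hessian $I$ at every point
of $X$. This changes neither the orbit $x$ nor condition \eqref{eq:star}. The Hessian
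in \eqref{eq:nonconj} becomes
\[
  Q_j-w_j\big(R(\nu_j)+\eta I\big)^{-1}.
\]
Here $Q_j$ is the restriction to $\nu_j^\perp$ of the Hessian of the same function on
$\R^{n+1}$. It does not depend on $\eta$, and it is positive definite because the
chords are transverse to the boundary. The polynomial
$\det\big(Q_j(R(\nu_j)+\eta I)-w_jI\big)$ in $\eta$ has leading coefficient
$\det Q_j\neq0$. So \eqref{eq:nonconj} holds for all small $\eta\neq0$.

\emph{Step 3.} Apply Theorem \ref{thm:connect} with a small $\delta$, and replace $h$ by
the resulting table $h_s$. Now $x$ has a cycle. Condition \eqref{eq:nonconj} still
holds, since $F$ has zero $2$-jet on $X$.

We claim that each orbit $\gamma$ of the cycle has two consecutive normals outside $X$.
Suppose that $\gamma$ is forward asymptotic to $x$; the case of $\bar x$ is the same.
Index the vertices $y_j$ of $\gamma$ so that $|y_j-x_j|\to0$ as $j\to+\infty$. For large
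$j$, the normal at $y_j$ lies in $X$ only if $y_j=x_j$. This cannot happen for two
consecutive indices, for then $\gamma=x$. Nor can it happen for two large indices $j-1$
and $j+1$. Indeed, $y_j$ would then be a critical point, close to $x_j$, of the function
in \eqref{eq:nonconj}, and so $y_j=x_j$ as well. Thus large indices with normal in $X$
are at least three apart, and the claim follows.

\emph{Step 4.} Choose two consecutive normals outside $X$ on each of the one or two orbits
of the cycle. The normals of these orbits approach $X$ as $j\to\pm\infty$. So each chosen
normal occurs only finitely many times, and it has a neighborhood which misses $X$ and
contains no other normal of the cycle. Let $G\geq0$ be a function supported in these
neighborhoods which has a non-degenerate zero at each chosen normal. For small $\eta$, the
table $h+\eta G$ has the same orbit $x$, with the same linearization, and the same cycle.

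Along an orbit $\gamma=(u_j)$ of the cycle, the Hessian $A$ is replaced by $A+\eta P$, where
\[
  \langle P\xi,\xi\rangle
  =\sum_jD^2G(u_j-u_{j+1})\big[\xi_j-\xi_{j+1},\,\xi_j-\xi_{j+1}\big].
\]
This is a finite sum of non-negative terms. If it vanishes, then
$\xi_j-\xi_{j+1}\in\R\nu_j$ at the two chosen consecutive reflections. So, by
\eqref{eq:jacobi}, we have $\langle P\xi,\xi\rangle>0$ for every non-zero solution of
$A\xi=0$.

The invariant manifolds have complementary dimensions. Hence they are transverse along
$\gamma$ unless $A+\eta P$ has a non-zero solution decaying exponentially in both
directions. Suppose that such solutions $\xi^\eta$ exist for a sequence of non-zero
$\eta\to0$. Normalize them by $|\xi^\eta_0|^2+|\xi^\eta_1|^2=1$. The tangent spaces to the
invariant manifolds at $(u_0,u_1)$ depend continuously on $\eta$. So a subsequence
converges termwise to a non-zero, exponentially decaying solution of $A\xi=0$. Summation by
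parts gives
\[
  0=\langle(A+\eta P)\xi^\eta,\xi\rangle=\eta\langle P\xi^\eta,\xi\rangle .
\]
Dividing by $\eta$ and passing to the limit, we get $\langle P\xi,\xi\rangle=0$, a
contradiction.

Thus, for all small $\eta\neq0$, the intersections along the cycle are transverse. Then $x$
has a transverse homoclinic orbit in the table $h+\eta G$. \qed

\subsection{Further remarks}

\begin{Remark}
Theorem \ref{thm:connect} can be applied to the table $h_{s_0}$ in place of $h$, with an
arbitrarily small $\delta$. Hence the parameters $s$ for which $x$ has a cycle are dense in
$[0,\delta]$. The proof gives no information on the measure of this set.
\end{Remark}

\begin{Remark}
Poincar\'e's conjecture has a stronger form, which asserts that generically the homoclinic
points are dense in $W^u(x)$ and $W^s(x)$. We do not prove this. The function $F$ has to be
positive away from the vertices of $x$, so the argument does not control where the
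homoclinic orbit goes.
\end{Remark}

\end{document}
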